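\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumptions}

\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\wS{\widetilde S}
\def\bS{\overline S}
\def\g{\gamma}

\title[On the harmonic measures of diffusions on surfaces]{On the harmonic measures of diffusions on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a closed surface of non-constant negative curvature, no elliptic diffusion has its harmonic measure in the visual class, in the Patterson--Sullivan class, or in the class of the Gibbs state of any smooth potential. The same holds for the measures attached to $\Delta+\lambda$, up to and including the bottom of the spectrum.
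\end{abstract}

\maketitle

\section{Introduction}

A diffusion on a closed negatively curved surface, once lifted to the universal cover, escapes to the circle at infinity. The law of its exit point is called the \emph{harmonic measure}. The geodesic flow provides two other measure classes on this circle: the \emph{visual} class, which comes from the Liouville measure, and the \emph{Patterson--Sullivan} class, which comes from the measure of maximal entropy. For Brownian motion in constant curvature the three classes coincide.

Such a coincidence is expected to be rigid. Sullivan's conjecture \cite{Su} predicts that, in every dimension, the harmonic measure of Brownian motion is in the visual class only for locally symmetric metrics. The parallel conjecture of Katok, which compares the two geodesic classes, is the subject of the recent preprint \cite{OA}. On surfaces the Brownian case is classical \cite{Ka,L90}.

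\medskip
\noindent{\bf Theorem (Katok, Ledrappier).}
{\it If the harmonic measure of the Brownian motion of a closed negatively curved surface is in the visual class or in the Patterson--Sullivan class, then the curvature is constant.}
\medskip

Behind this theorem lies conformal invariance: up to a time change, the Brownian motion of a surface is that of its uniformizing hyperbolic metric. This reduction is lost as soon as the generator has a drift or a potential, even a constant one. The following problem therefore remains. {\it Can the visual or the Patterson--Sullivan class of a surface of variable curvature be realized by some other diffusion, or by one of the operators $\Delta+\lambda$?}

For random walks on the fundamental group the answer depends on the range of the walk. Connell and Muchnik \cite{CM} realized Gibbs classes by walks of infinite support. In constant curvature, B\'enard \cite{Be} and Kosenko--Tiozzo \cite{KT} have just shown that a finitely supported walk never realizes the visual class (see \cite{Bo} for higher dimensions). Diffusions behave differently from finitely supported walks, since in constant curvature they do realize it. To our knowledge, in variable curvature the problem was open beyond Riemannian Laplacians. We solve it for all closed negatively curved surfaces, with no pinching condition.

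\medskip
Throughout, $(S,g)$ is a closed connected oriented $C^\infty$ surface of negative curvature, $\wS$ is its universal cover, $\Gamma$ is the deck group and $o\in\wS$ is a base point. For $\g\in\Gamma\setminus\{1\}$, we write $\ell(\g)$ for the length of the corresponding closed geodesic and $e^{\pm\chi(\g)}$, with $\chi(\g)>0$, for the eigenvalues of its Poincar\'e map.

Let $\cL$ be a second order elliptic operator on $S$ with smooth real coefficients, lifted to $\wS$. It need not be symmetric, and its principal part need not be related to $g$. We call $\cL$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $\cL$ is \emph{weakly coercive}, that is, $\cL+\varepsilon$ has a positive supersolution on $\wS$ for some $\varepsilon>0$;
\item $\cL=\Delta+\lambda_0$, where $\lambda_0$ is the bottom of the spectrum of $-\Delta$ on $\wS$.
\end{itemize}
The first case contains all generators of diffusions and all $\Delta+\lambda$ with $\lambda<\lambda_0$. An admissible operator has a minimal positive Green function $G$ on $\wS$.

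\begin{definition}[{\bf Green Length Spectrum}]
{\it The Green length of $\g\in\Gamma\setminus\{1\}$ is}
\[
\ell_\cL(\g):=-\lim_{n\to+\infty}\frac1n\log G(o,\g^no).
\]
\end{definition}

The Green lengths determine the class of the harmonic measure and are determined by it. The numbers $\chi(\g)$ play the same role for the visual class, and the numbers $h_{\rm top}\,\ell(\g)$ for the Patterson--Sullivan class. Our problem is thus one of comparing marked spectra.

\subsection{Main result}

\begin{maintheorem}
Let $\cL$ be admissible, and suppose that one of the following holds.
\begin{enumerate}
\item There is $f\in C^\infty(T^1S)$ such that $\ell_\cL(\g)=\int_\g f$ for all $\g$.
\item There are $a,b\in\R$ such that $\ell_\cL(\g)=a\,\ell(\g)+b\,\chi(\g)$ for all $\g$.
\end{enumerate}
Then $g$ has constant curvature. Moreover, $\ell_\cL$ is the sum of a non-zero multiple of $\ell$ and a homomorphism $\Gamma\to\R$.
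\end{maintheorem}

Say that a measure class on $\partial\wS$ is \emph{geometric} if it comes from the equilibrium state of a $C^\infty$ potential or of a multiple of the unstable Jacobian potential. The Patterson--Sullivan class and the visual class are geometric.

\begin{corollary}\label{cor:diff}
If the curvature of $g$ is not constant, then the harmonic measure of every elliptic diffusion with smooth coefficients on $S$ is singular with respect to every geometric class.
\end{corollary}

Let $K_\lambda$ be the Martin kernel of $\Delta+\lambda$, and let $b_\xi$ be the Busemann function of $\xi$ that vanishes at $o$.

\begin{corollary}\label{cor:lambda}
Let $\lambda\le\lambda_0$, and let $(\nu_x)_{x\in\wS}$ be a $\Gamma$-equivariant family of finite measures on $\partial\wS$ with
\[
\frac{d\nu_x}{d\nu_o}(\xi)=K_\lambda(x,\xi)^{\tau}\,e^{-\sigma b_\xi(x)},\qquad \tau\neq0,\quad \sigma\in\R .
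\]
If the curvature of $g$ is not constant, then $\nu_o$ is singular with respect to every geometric class.
\end{corollary}

The case $\lambda=\lambda_0$, $\tau=2$, $\sigma=0$ is the family of Ledrappier and Lim \cite{LL}. It appears in the local limit theorem for the heat kernel, and it minimizes Mohsen's Rayleigh quotient \cite{Mo}.

\begin{remark}
In curvature $-1$ the operator $\Delta-a(a-1)$, $a\ge1/2$, has Green length $a\ell$, so the exceptional case does occur. For $\cL=\Delta$ our argument gives the theorem of Katok and Ledrappier without uniformization.
\end{remark}

\begin{remark}
The proof combines two known mechanisms. The first is the total positivity of boundary kernels of planar Markov processes \cite{KM,IM,Fo}, which we adapt to the circle at infinity. The second is the expansion of the action of orbits that spend a long time near a hyperbolic periodic orbit. Its first term was used in \cite{HKS} to recover eigenvalues from lengths. Its resonant terms were used in \cite{DKL,DLVY,GRH,Go} to recover Birkhoff invariants and related cocycles. The new point is that total positivity forbids these resonant terms.
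\end{remark}

\medskip
\noindent{\bf Organization of the article.}
Sections \ref{sec2} and \ref{sec3} collect what we need about the geodesic flow and about cross ratios. Section \ref{sec4} isolates the properties of the Green function that are used. Section \ref{sec5} contains the planar argument, and Section \ref{sec6} the expansion and the proofs of the results above. The steps are as follows.
\begin{itemize}
\item The Green lengths determine the Na\"im kernel of $\cL$, up to positive factors depending on one variable.
\item A combination of $m$ columns of this kernel changes sign fewer than $m$ times.
\item Under (1) or (2), the kernel can be expanded along geodesics that wind $n$ times around a closed one. If a resonant term is present, some combination of three or four columns changes sign too often.
\item Hence all first Birkhoff invariants vanish, and this forces constant curvature.
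\end{itemize}

\section{The geodesic flow}\label{sec2}

Let $X$ be the geodesic vector field and $\alpha$ the contact form on $T^1S$. Let $k^u,k^s>0$ be the curvatures of the unstable and stable horocycles, so that unstable and stable Jacobi fields satisfy
\[
(J^u)'=k^uJ^u,\qquad (J^s)'=-k^sJ^s .
\]
Both functions are H\"older. The function $k^u$ is smooth along weak unstable leaves and $k^s$ along weak stable leaves, with bounded derivatives. We have $\int_\g k^u=\chi(\g)$.

Fix $\g$, and put $\chi=\chi(\g)$ and $\mu=e^{-\chi}$. Let $\Sigma\subset T^1\wS$ be a small disc transverse to the flow at a point of the axis of $\g$. Its points parametrize the nearby oriented geodesics. The Poincar\'e map $T$ consists in flowing from $\Sigma$ to $\g\Sigma$ and applying $\g^{-1}$. By the symplectic Sternberg theorem \cite{St,BLW}, there are $C^\infty$ coordinates $(p,q)$ on $\Sigma$ with $d\alpha=dp\wedge dq$ and
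\begin{equation}\label{bnf}
T(p,q)=\big(p\,e^{\Lambda(pq)},\,q\,e^{-\Lambda(pq)}\big),\qquad \Lambda(w)=\chi+c\,w+O(w^2).
\end{equation}
The number $c=c(\g)$ is the \emph{first Birkhoff invariant}. Writing $w=pq$, we have
\begin{equation}\label{pullback}
T^*(q\,dp)=q\,dp+w\Lambda'(w)\,dw .
\end{equation}

Up to a non-zero factor, $c(\g)$ is the period on $\g$ of the Anosov cocycle. If all these periods vanish, the weak foliations are $C^\infty$ by \cite{HK}, and then \cite{Gh} applies. This gives:

\begin{theorem}[Hurder--Katok, Ghys]\label{thm:HKG}
If $c(\g)=0$ for all $\g$, then $g$ has constant curvature.
\end{theorem}

For $f\in C^\infty(T^1S)$, let $I_f(p,q)$ be the integral of $f$ along the orbit from $(p,q)$ to $\g\Sigma$, and put
\[
\kappa_f=\kappa_f(\g):=\partial_p\partial_qI_f(0).
\]
Since $T$ has no quadratic terms, the mixed derivative at $0$ of any smooth coboundary $\Phi\circ T-\Phi$ is zero. In particular $\kappa_1=0$: this follows from $T^*\alpha=\alpha+dI_1$ and \eqref{pullback}, because $\alpha+q\,dp$ is exact on $\Sigma$.

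Set $\bar I=I_f-I_f(0)$ and
\begin{equation}\label{Phi}
\Phi(p,q)=\sum_{j\ge1}\bar I(\mu^jp,0)-\sum_{j\ge0}\bar I(0,\mu^jq).
\end{equation}
Then $\Phi$ is smooth and $\Phi\circ T-\Phi=\bar I$ on both axes. Therefore
\begin{equation}\label{cob}
\bar I=\Phi\circ T-\Phi+pq\,Z(p,q),\qquad Z\in C^\infty,\quad Z(0)=\kappa_f .
\end{equation}

We also use the following result of \cite{FH}, combined with Liv\v{s}ic's theorem.

\medskip
\noindent{\bf Theorem (Foulon--Hasselblatt).}
{\it Consider a $C^\infty$ volume preserving Anosov flow on a closed $3$-manifold. At each periodic orbit take a transversal containing the local strong stable and unstable manifolds. If the mixed second derivative of the return time vanishes at every periodic orbit, then $E^s\oplus E^u$ is $C^\infty$.}

\begin{corollary}\label{cor:FH}
If $\kappa_f(\g)=0$ for all $\g$, then there are $a\in\R$ and a homomorphism $\rho:\Gamma\to\R$ such that $\int_\g f=a\ell(\g)+\rho(\g)$ for all $\g$.
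\end{corollary}

\begin{proof}
As $\kappa_1=0$, we may add a constant and assume $f>0$. The flow of $X/f$ is Anosov and volume preserving, and its return time to $\Sigma$ is $I_f$. By \eqref{cob}, sliding $\Sigma$ along this flow turns the return time into $I_f(0)+pqZ$. The axes then lie in the strong manifolds, and the mixed derivative is $\kappa_f=0$.

By the theorem above, the invariant $1$-form $\beta$ with kernel $E^s\oplus E^u$ and $\beta(X/f)=1$ is smooth. It satisfies $i_Xd\beta=0$. Hence $d\beta$ is the product of $d\alpha$ with a flow invariant function, which is a constant $a$. Thus $f=a+(\beta-a\alpha)(X)$, and $\beta-a\alpha$ is closed. Finally, $H^1(T^1S;\R)=H^1(S;\R)$, because the Euler class of $S$ is not zero.
\end{proof}

\section{Na\"im kernels and lengths}\label{sec3}

Let $\bS=\wS\cup\partial\wS$, a closed disc, and let $\g^\pm$ be the attracting and repelling fixed points of $\g$. In this section $G(x,y)$ is any positive continuous $\Gamma$-invariant function of two distinct points of $\wS$. We say that $G$ \emph{has a Na\"im kernel} if
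\[
\Theta(x,y):=\frac{G(x,y)}{G(x,o)\,G(o,y)}
\]
extends to a positive continuous function on pairs of distinct points of $\bS\setminus\{o\}$. For boundary points with $\{\eta,\eta'\}\cap\{\xi,\xi'\}=\emptyset$, define the \emph{cross ratio}
\[
[\eta,\eta';\xi,\xi']:=\frac{\Theta(\eta,\xi)\,\Theta(\eta',\xi')}{\Theta(\eta,\xi')\,\Theta(\eta',\xi)} .
\]
It is the limit of the same expression in $G$, so it is $\Gamma$-invariant. The next statement is a version of a formula of Otal \cite{Ot}.

\begin{proposition}\label{prop:cr}
If $G$ has a Na\"im kernel, then $\ell_G(\g)=-\lim\frac1n\log G(o,\g^no)$ exists. If $G$ and $G'$ both have Na\"im kernels and $\ell_G-\ell_{G'}$ is a homomorphism, then their cross ratios are equal.
\end{proposition}

\begin{proof}
By invariance,
\begin{equation}\label{mult}
G(o,\g_1\g_2o)=\Theta(\g_1^{-1}o,\g_2o)\,G(o,\g_1o)\,G(o,\g_2o).
\end{equation}
Taking $\g_1=\g$ and $\g_2=\g^n$, we see that $G(o,\g^{n+1}o)/G(o,\g^no)$ converges, and that
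\begin{equation}\label{length}
e^{-\ell_G(\g)}=\Theta(\g^{-1}o,\g^+)\,G(o,\g o).
\end{equation}
Suppose that the four points $\g_1^\pm,\g_2^\pm$ are distinct. Then $(\g_1^m\g_2^m)^+\to\g_1^+$ and $(\g_1^m\g_2^m)^{-1}o\to\g_2^-$. From \eqref{mult} and \eqref{length} we get
\[
\exp\big(\ell_G(\g_1^m)+\ell_G(\g_2^m)-\ell_G(\g_1^m\g_2^m)\big)\longrightarrow[\g_1^-,\g_2^-;\g_2^+,\g_1^+].
\]
A homomorphism does not contribute to the left side. The pairs $(\g^-,\g^+)$ are dense in $\partial\wS\times\partial\wS$, so the claim follows by continuity.
\end{proof}

Let $\psi$ be a H\"older function on $T^1S$, and put $G_\psi(x,y)=\exp(-\int_x^y\psi)$, the integral being taken along the oriented geodesic segment. Asymptotic geodesics converge exponentially fast. It follows that $G_\psi$ has a Na\"im kernel and that $\ell_{G_\psi}(\g)=\int_\g\psi$ (see \cite{L95,PPS}). Its cross ratio is given by
\begin{equation}\label{four}
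-\log[\eta,\eta';\xi,\xi']_\psi=\int_\eta^\xi\psi+\int_{\eta'}^{\xi'}\psi-\int_\eta^{\xi'}\psi-\int_{\eta'}^\xi\psi .
\end{equation}
On the right, the two geodesics that share an endpoint are cut off at points whose distance tends to zero, and one passes to the limit.

\section{The assumptions on the Green function}\label{sec4}

Let $B_j$ be the disc of radius $j$ about $o$, and let $G_j$ be the Dirichlet Green function of $\cL$ in $B_j$. Our convention is that $G_j(\cdot,y)$ solves $\cL v=0$ away from $y$. Apart from local elliptic theory, the proof of the Main Theorem uses only the following.

\begin{assumption}\
\begin{enumerate}
\item[(A1)] The $G_j$ are positive and increase to a Green function $G$.
\item[(A2)] $G$ has a Na\"im kernel $\Theta$.
\item[(A3)] For each $\xi\in\partial\wS$, $\Theta(x,\xi)\to+\infty$ as $x\to\xi$ in $\bS\setminus\{\xi\}$.
\end{enumerate}
\end{assumption}

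For admissible operators, (A1) and the three estimates below are known. The weakly coercive case is Ancona's theory \cite{An87,An90} (see also \cite{AS,Ha}). The case of $\Delta+\lambda_0$ is in \cite{LL}.
\begin{enumerate}
\item[(i)] $G(x,y)\le C\,G(x,z)G(z,y)$ if $z$ is within distance $1$ of $[x,y]$ and at distance at least $1$ from $x$ and $y$.
\item[(ii)] If $R$ is large and the four segments from $\{x,x'\}$ to $\{y,y'\}$ run within distance $1$ of a common segment of length $R$, then
\[
\Big|\log\frac{G(x,y)\,G(x',y')}{G(x,y')\,G(x',y)}\Big|\le Ce^{-\varepsilon R}.
\]
\item[(iii)] $G(o,z)G(z,o)\to0$ as $z\to\infty$.
\end{enumerate}

\begin{proposition}
Admissible operators satisfy {\rm(A2)} and {\rm(A3)}.
\end{proposition}

\begin{proof}
By (ii) with $y'=o$, the ratio $\Theta(x,y)/\Theta(x',y)$ tends to $1$ as $x,x'\to\eta\in\partial\wS$, uniformly for $y$ outside a neighborhood of $\eta$. The same holds in the second variable. This gives (A2).

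Harnack's inequality and the minimality of $G$ give $G(x,y)\ge C^{-1}G(x,z)G(z,y)$ for every $z$ at distance at least $1$ from $x$ and $y$. Fix $z$ far out on the ray $[o,\xi)$. For $x,y$ close to $\xi$, apply (i) to $G(x,o)$ and to $G(o,y)$. We obtain
\[
\Theta(x,y)\ge \frac{C^{-3}}{G(z,o)\,G(o,z)},
\]
and (A3) follows from (iii).
\end{proof}

The \emph{Martin kernel} is
\[
K(x,\xi)=\lim_{y\to\xi}\frac{G(x,y)}{G(o,y)}=\Theta(x,\xi)\,G(x,o).
\]
By Harnack's inequality, $K(\cdot,\xi)$ is a positive solution of $\cL v=0$ on all of $\wS$. Dividing by it removes the term of order zero from $\cL$. Hence the maximum principle holds on every bounded open set: a solution that is non-positive on the boundary is non-positive inside.

\section{Sign changes of the Na\"im kernel}\label{sec5}

We say that a function on an arc has $m$ \emph{sign changes} if it takes non-zero values of alternating signs at $m+1$ points, listed in order along the arc.

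\begin{proposition}\label{prop:sign}
Let $\mathcal I,\mathcal J\subset\partial\wS$ be disjoint closed arcs. For any $\xi_1,\dots,\xi_m\in\mathcal I$ and $e_1,\dots,e_m\in\R$, the function
\[
N(\eta)=\sum_{i=1}^m e_i\,\Theta(\eta,\xi_i)
\]
does not have $m$ sign changes on $\mathcal J$.
\end{proposition}

\begin{proof}
We may assume that the $\xi_i$ are distinct and that no $e_i$ is zero. Suppose that $N$ alternates at $\eta_0,\dots,\eta_m$. Label the points so that their cyclic order is
\[
\eta_0,\dots,\eta_m,\ \xi_m,\dots,\xi_1 .
\]
Consider the solution $v=\sum e_iK(\cdot,\xi_i)$. We have $v/G(\cdot,o)=\sum e_i\Theta(\cdot,\xi_i)$. By (A2) and (A3), each of the $2m+1$ marked points has a half-disc neighborhood in $\bS$ on whose intersection with $\wS$ the function $v$ does not vanish. The sign of $v$ is that of $N(\eta_l)$ near $\eta_l$, and that of $e_i$ near $\xi_i$.

Let $D_l$ be the component of $\{v\ne0\}$ containing the open half-disc at $\eta_l$. We claim that its closure in $\bS$ contains some $\xi_i$.

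Suppose it does not. Then $|v|\le C\,G(\cdot,o)$ on $D_l$. Away from $o$ this follows from (A2) and compactness, and near $o$ it holds because $v$ is bounded. The function $C(G-G_j)(\cdot,o)$ is a non-negative solution in $B_j$, since the singularities cancel. It dominates $|v|$ on the boundary of $D_l\cap B_j$, because $v=0$ on $\partial D_l\cap\wS$ and $G_j=0$ on $\partial B_j$. By the maximum principle,
\[
|v|\le C\,(G-G_j)(\cdot,o)\quad\text{on } D_l\cap B_j .
\]
Letting $j\to\infty$ and using (A1), we get $v=0$ on $D_l$. This is absurd, and the claim is proved.

Hence $D_l$ meets the open half-disc at some $\xi_{i(l)}$, and therefore contains it. So $\eta_l$ and $\xi_{i(l)}$ are the endpoints of an arc lying in $D_l$. The signs of $v$ on $D_l$ and $D_{l+1}$ are opposite, so the corresponding two arcs are disjoint, endpoints included. The endpoints of disjoint arcs in a disc cannot be linked, which gives $i(l)<i(l+1)$. Thus $1\le i(0)<\dots<i(m)\le m$, a contradiction.
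\end{proof}

\section{Birkhoff invariants of the closed geodesics}\label{sec6}

Fix $\g$ and the coordinates \eqref{bnf}. Let $\delta>0$ be small and let $r,s\in[-\delta,\delta]$. The geodesic through $(r,0)$ goes from $\g^-$ to a point $\xi(r)$. The geodesic through $(0,s)$ goes from a point $\eta(s)$ to $\g^+$. The maps $\xi$ and $\eta$ are homeomorphisms onto disjoint arcs around $\g^+$ and $\g^-$, and
\[
\g\,\xi(r)=\xi(\mu r),\qquad \g^{-1}\eta(s)=\eta(\mu s).
\]
The geodesics ending at $\xi(r)$ cut $\Sigma$ along a smooth \emph{stable curve} $p=F_r(q)$, with $F_r(0)=r$. Those starting at $\eta(s)$ cut it along a smooth \emph{unstable curve} $q=H_s(p)$, with $H_s(0)=s$.

For a H\"older function $\psi$ put
\[
\cK_\psi(r,s)=[\eta(s),\g^-;\xi(r),\g^+]_\psi .
\]
Invariance of the cross ratio gives
\begin{equation}\label{inv}
\cK_\psi(\mu r,s)=\cK_\psi(r,\mu s).
\end{equation}
From now on $t=\mu^n$ and $n\to+\infty$. Implied constants may depend on $r$ and $s$; no regularity in these two variables will be needed.

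\begin{theorem}\label{thm:exp}
Let $D_\psi=-\log\cK_\psi(tr,s)$, and let $f\in C^\infty(T^1S)$. There are functions $A_f,B_f,A_u,B_u$ on $[-\delta,\delta]$ such that
\begin{align}
D_f&=t\,\big[A_f(r)\,s+r\,B_f(s)+\kappa_f\,n\,rs\big]+O(nt^{3/2}),\label{expf}\\
D_{k^u}&=t\,\big[A_u(r)\,s+r\,B_u(s)+2c\,n\,rs\big]+O(n^2t^2),\label{expu}\\
D_1&=-t\,rs-\frac{t^2}2\big[F_r'(0)\,s^2+r^2H_s'(0)-c\,n\,r^2s^2\big]+O(n^2t^3).\label{exp1}
\end{align}
\end{theorem}

\begin{proof}
Let $z_0=(p_0,q_0)\in\Sigma$ represent the geodesic from $\eta(s)$ to $\xi(tr)$. For $0\le j\le n$, the point $z_j=(p_j,q_j)=T^jz_0$ represents the geodesic from $\eta(\mu^js)$ to $\xi(\mu^{n-j}r)$, so it stays close to the origin. Put $w=p_0q_0$ and $E=e^{-n\Lambda(w)}$. Then
\[
q_0=H_s(p_0),\quad p_n=F_r(q_n),\quad p_0=Ep_n,\quad q_n=Eq_0,\quad w=Ep_nq_0 .
\]
Since $\Lambda\ge\chi/2$ near $0$, we have $nw\to0$. Hence $E\sim t$, and $w,p_0,q_n$ are $O(t)$. Substituting back, we find
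\begin{equation}\label{passage}
p_0=tr+O(nt^2),\qquad q_n=ts+O(nt^2),\qquad w=t\,rs+O(nt^2).
\end{equation}
It follows that $E=t\,(1-c\,nt\,rs+O(n^2t^2))$, and a second substitution gives
\begin{equation}\label{w}
w=t\,rs+t^2\big[F_r'(0)\,s^2+r^2H_s'(0)-c\,n\,r^2s^2\big]+O(n^2t^3).
\end{equation}
The four geodesics in \eqref{four} pass through $z_0$ and $0$, with sign $+$, and through $(0,s)$ and $(tr,0)$, with sign $-$. We treat the three potentials in turn.

\medskip
\noindent$\bullet$ {\it A smooth potential.}
Cut the four integrals at $\Sigma$ and at $\g^n\Sigma$. Let $R^-(p)$ be the difference between the integrals of $f$ over the pasts of $(p,H_s(p))$ and of $(0,s)$. Let $R^+(q)$ be the difference between the integrals over the futures of $(F_r(q),q)$ and of $(r,0)$. These functions vanish at $0$. They are smooth, because derivatives along strong leaves decay exponentially under the integrals. The function $R^-$ does not depend on $r$, and $R^+$ does not depend on $s$. We have
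\[
D_f=R^-(p_0)+R^+(q_n)+\sum_{j=0}^{n-1}\bar I(z_j)-\sum_{j\ge0}\bar I(0,\mu^js)-\sum_{j\ge1}\bar I(\mu^jr,0).
\]
By \eqref{Phi} and \eqref{cob}, this equals
\[
\big(R^-(p_0)-\Phi(z_0)+\Phi(0,s)\big)+\big(R^+(q_n)+\Phi(z_n)-\Phi(r,0)\big)+w\sum_{j=0}^{n-1}Z(z_j).
\]
The first bracket is a smooth function of $p_0$ that vanishes at $0$. By \eqref{passage} it equals $tr$ times a function of $s$, up to $O(nt^2)$. In the same way the second bracket is $ts$ times a function of $r$, up to $O(nt^2)$.

Next, $z_j=(0,\mu^js)+O(t^{1/2})$ for $j\le n/2$, and $z_j=(\mu^{n-j}r,0)+O(t^{1/2})$ for $j>n/2$. Therefore
\[
\sum_{j=0}^{n-1}Z(z_j)=n\kappa_f+\sum_{j\ge0}\big(Z(0,\mu^js)-\kappa_f\big)+\sum_{j\ge1}\big(Z(\mu^jr,0)-\kappa_f\big)+O(nt^{1/2}).
\]
Multiplying by $w=t\,rs+O(nt^2)$, we obtain \eqref{expf}.

\medskip
\noindent$\bullet$ {\it The unstable Jacobian.}
Tangent vectors to $\Sigma$ correspond to normal Jacobi fields, and $d\alpha$ corresponds to the Wronskian, up to sign. On each of the four geodesics, normalize $J^u$ by $dp=1$ at $\Sigma$, and $J^s$ by $dq=1$ at $\g^n\Sigma$. The quantity $W=(k^u+k^s)|J^uJ^s|$ is the absolute value of their Wronskian, so it is constant. Hence, between times $\tau_-$ and $\tau_+$,
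\[
\int_{\tau_-}^{\tau_+}k^u=\log W-\log|J^u(\tau_-)|-\log|J^s(\tau_+)|-\log(k^u+k^s)(\tau_+).
\]
Insert this in \eqref{four}. The last terms cancel in the limit.

The terms with $J^u$ coming from $(tr,0)$ and from $0$ also cancel, because $T$ is linear on the $p$-axis. Those coming from $z_0$ and from $(0,s)$ converge to a function $R^-(p_0)$ that vanishes at $0$ and does not depend on $r$. It is smooth, because $k^u$ is smooth along weak unstable leaves. Symmetrically, the terms with $J^s$ give a smooth function $R^+(q_n)$ that vanishes at $0$ and does not depend on $s$.

On the three geodesics that meet the axes, $W=e^{n\chi}$. For the fourth, write $DT^n_{z_0}(1,H_s'(p_0))=(\dot p,\dot q)$. From \eqref{bnf},
\[
\dot p=e^{n\Lambda(w)}\Big(1+n\Lambda'(w)\big(w+p_0^2H_s'(p_0)\big)\Big),\qquad \dot q=O(nt).
\]
So on this geodesic
\[
W=|\dot p-F_r'(q_n)\,\dot q|=e^{n\chi}\big(1+2c\,nw+O(n^2t^2)\big).
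\]
We conclude that $D_{k^u}=R^-(p_0)+R^+(q_n)+2c\,nw+O(n^2t^2)$. Together with \eqref{passage}, this is \eqref{expu}.

\medskip
\noindent$\bullet$ {\it The length.}
On a weak stable or unstable leaf, $\alpha$ is the differential of the time function whose level sets are the strong leaves. So \eqref{four} gives
\[
D_1=\oint\alpha=-\oint q\,dp,
\]
where the loop follows stable and unstable curves through $0$, $(0,s)$, $z_0$ and $(tr,0)$, in this order. The two sides on the axes contribute nothing to $\oint q\,dp$. The side from $(0,s)$ to $z_0$ contributes
\[
\int_0^{p_0}H_s(p)\,dp=w-\frac{t^2}2\,r^2H_s'(0)+O(nt^3).
\]
The map $T^n$ sends the remaining side to the arc of $p=F_r(q)$ from $z_n$ to $(r,0)$. By \eqref{pullback}, this side contributes
\[
\int_{q_n}^0qF_r'(q)\,dq+n\int_0^w\tau\Lambda'(\tau)\,d\tau=-\frac{t^2}2F_r'(0)\,s^2+\frac{t^2}2\,c\,n\,r^2s^2+O(n^2t^3).
\]
Adding the two contributions and using \eqref{w}, we obtain \eqref{exp1}.
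\end{proof}

We now show that the terms containing the factor $n$ are incompatible with Proposition \ref{prop:sign}.

\begin{lemma}\label{lem:res}
Let $\cK:[-\delta,\delta]^2\to\R$ satisfy $\cK(\mu r,s)=\cK(r,\mu s)$. Assume that, for every $m$, no combination of $m$ of the functions $\cK(r,\cdot)$ has $m$ sign changes. Let $k\in\{1,2\}$, and suppose that for all $r,s$
\begin{equation}\label{model}
\cK(tr,s)=1+a\,t\,rs+t^k\big[A(r)\,s^k+r^kB(s)+\kappa\,n\,r^ks^k\big]+o(t^k/n),
\end{equation}
where $a$ and $\kappa$ are constants, and $a=0$ if $k=1$. Then $\kappa=0$.
\end{lemma}

\begin{proof}
Apply \eqref{model} to the three equal numbers $\cK(\mu^{n+1}r,s)$, $\cK(\mu^n(\mu r),s)$ and $\cK(\mu^nr,\mu s)$. Comparing the results, we get
\begin{equation}\label{jordan}
A(\mu r)=\mu^k\big(A(r)+\kappa r^k\big),\qquad B(\mu s)=\mu^k\big(B(s)+\kappa s^k\big).
\end{equation}
In particular $B(0)=0$.

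Suppose that $\kappa\ne0$. Then $A$ is not a polynomial, since for a polynomial $A(\mu r)-\mu^kA(r)$ has no term in $r^k$. So $1,r,\dots,r^k,A$ are linearly independent, and they remain so on a suitable set of $k+2$ points $r_i$. Given $\theta_0,\theta_1\in\R$, we can therefore solve
\[
\sum e_i=-\theta_0,\qquad \sum e_ir_i^k=t^{-k},\qquad \sum e_iA(r_i)=-t^{-k}(\theta_1+\kappa n),
\]
together with $\sum e_ir_i=0$ when $k=2$. The solution satisfies $e_i=O(nt^{-k})$. By \eqref{model},
\[
\sum_i e_i\,\cK(tr_i,s)\longrightarrow N(s):=B(s)-\theta_1s^k-\theta_0\qquad\text{for every } s.
\]
A strict alternation of $N$ at finitely many points would persist for large $n$. Hence $N$ does not have $k+2$ sign changes, whatever $\theta_0$ and $\theta_1$ are.

Assume $\kappa>0$; for $\kappa<0$ all inequalities and signs below are reversed. By \eqref{jordan},
\[
\frac{B(\mu^js)}{(\mu^js)^k}=\frac{B(s)}{s^k}+\kappa j .
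\]
Choose $\theta_1$ so that $B(s)/s^k<\theta_1$ at $s=\pm\delta$. Then choose $j$ so that $B(s)/s^k>\theta_1$ at $s=\pm\mu^j\delta$.

If $k=1$, take $\theta_0=0$. At the points $-\delta,\ -\mu^j\delta,\ \mu^j\delta,\ \delta$ the signs of $N$ are $+,-,+,-$.

If $k=2$, take $\theta_0>0$ small. At the points $-\delta,\ -\mu^j\delta,\ 0,\ \mu^j\delta,\ \delta$ the signs are $-,+,-,+,-$.

In both cases $N$ has $k+2$ sign changes, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\psi=f$ in case (1), and $\psi=a+bk^u$ in case (2). By Proposition \ref{prop:cr}, the Green function and $G_\psi$ have the same cross ratio. So, for every $\g$, the function $\cK_\psi(r,s)$ equals $\Theta(\eta(s),\xi(r))$ times a positive function of $r$ and a positive function of $s$. By \eqref{inv} and Proposition \ref{prop:sign}, it satisfies the first two hypotheses of Lemma \ref{lem:res}.

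Suppose that (2) holds with $b\ne0$. By \eqref{expu} and \eqref{exp1}, the function $\cK_\psi(tr,s)=\exp(-aD_1-bD_{k^u})$ has the form \eqref{model}, with $k=1$ and $\kappa=-2b\,c(\g)$. Thus $c(\g)=0$ for all $\g$, and the curvature is constant by Theorem \ref{thm:HKG}. Then $k^u$ is constant, and (1) holds as well. Case (2) with $b=0$ is also an instance of (1).

Suppose now that (1) holds. By \eqref{expf}, Lemma \ref{lem:res} applies with $k=1$ and $\kappa=-\kappa_f(\g)$. So $\kappa_f(\g)=0$ for all $\g$. Corollary \ref{cor:FH} gives $\ell_\cL=a'\ell+\rho$, where $a'\in\R$ and $\rho$ is a homomorphism. By Proposition \ref{prop:cr}, the cross ratio of the Green function is that of the constant potential $a'$. By (A3) this cross ratio is unbounded, so $a'\ne0$.

From \eqref{exp1} we get
\[
\cK_{a'}(tr,s)=1+a't\,rs+\frac{a't^2}2\Big[\big(F_r'(0)+a'r^2\big)s^2+r^2H_s'(0)-c\,n\,r^2s^2\Big]+O(n^2t^3).
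\]
Lemma \ref{lem:res} with $k=2$ gives $a'c(\g)=0$ for all $\g$. By Theorem \ref{thm:HKG}, the curvature is constant.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:diff} and \ref{cor:lambda}]
We use the following facts from \cite{L95} (see also \cite{PPS}). Consider equivariant families $(\nu_x)$ of equivalent finite measures on $\partial\wS$ for which $\log(d\nu_x/d\nu_o)$ is H\"older. The \emph{periods} of such a family are the numbers
\[
-\log\frac{d\nu_{\g^{-1}o}}{d\nu_o}(\g^+).
\]
Two such families that are not mutually singular have the same periods. The family attached to the equilibrium state of a H\"older potential $\varphi$, of pressure $P$, has periods $\int_\g(P-\varphi)$. So the periods of a geometric class have one of the two forms in the Main Theorem.

Let $\cL$ generate a diffusion, and let $\mathfrak m$ be its smooth invariant measure on $S$, lifted to $\wS$. For $v$ vanishing on $\partial B_j$, the integral $-\int_{B_j}v\,\cL v\,d\mathfrak m$ is comparable to the Dirichlet energy of $v$, with constants independent of $j$. Since $\lambda_0>0$, the principal Dirichlet eigenvalues of $-\cL$ on the discs $B_j$ are bounded below by a positive constant. Hence $\cL$ is weakly coercive.

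The harmonic measures of $\cL$ satisfy $d\nu_x/d\nu_o=K(x,\cdot)$, which is H\"older by (ii). By \eqref{length}, their periods are the numbers $\ell_\cL(\g)$. Corollary \ref{cor:diff} now follows from the Main Theorem.

The family in Corollary \ref{cor:lambda} has periods $\tau\ell_{\Delta+\lambda}+\sigma\ell$. If it is not singular with respect to a geometric class, then $\ell_{\Delta+\lambda}$ satisfies (1) or (2), because $\tau\ne0$. Again the curvature is constant.
\end{proof}

\begin{remark}
Two extensions are not covered by this argument.
\begin{itemize}
\item Proposition \ref{prop:sign} depends on the fact that linked arcs in a disc must meet. It has no counterpart in dimension three or more, and we prove nothing about Sullivan's conjecture there.
\item For a mixed potential $f+bk^u$, with $f$ non-constant and $b\ne0$, Lemma \ref{lem:res} gives only the relation $\kappa_f(\g)+2b\,c(\g)=0$ for all $\g$. To exclude such a cancellation by this method, one would need further terms in Theorem \ref{thm:exp}.
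\end{itemize}
\end{remark}

\end{document}
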